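\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\SSS}{\mathcal S}
\newcommand{\A}{\mathsf A}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\newcommand{\pr}{\preccurlyeq}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sym}{sym}

\title[Internal waves beneath a free surface]{Large-amplitude internal solitary waves and bores beneath a free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

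\begin{document}
\begin{abstract}
We construct large-amplitude internal solitary waves for the two-dimensional Euler equations with a free upper surface. These waves are far slower than long surface waves, so they resonate with short ones and are generally expected to carry ripples that do not decay.

Suppose that a stratification supports a monotone bore between supercritical flows in the rigid-lid Boussinesq approximation. We prove that for every sufficiently small density contrast, the exact problem has infinitely many exponentially localized solitary waves with essentially the amplitude of that bore. It also has a bore whose downstream ripples are smaller than every power of the density contrast. The results apply to two homogeneous layers at rest, arbitrarily far from the weakly nonlinear regime.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

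The density of sea water varies by only a few parts per thousand, so internal waves can be very tall and yet very slow. Those recorded in the Lombok Strait exceed 100 meters in amplitude while traveling at about 2 m/s \cite{Susanto}, a small fraction of the speed of a long surface wave. As such waves grow, they often broaden and develop a flat top \cite{HM}.

The existing large-amplitude theory has two parts. In the first, the sea surface is replaced by a rigid lid. There Amick \cite{Amick} and Amick--Turner \cite{AT} constructed solitary waves, Turner and Vanden-Broeck \cite{TVB} computed their broadening, and Chen, Walsh, and Wheeler \cite{CWWfronts,CWWextreme} obtained global curves of bores. In the second part the surface is free. Global curves of solitary waves were found by Chen, Walsh, and Wheeler \cite{CWW18} for continuous stratification and by Sinambela \cite{Sin} for two layers. All of the latter waves are \emph{supercritical}, meaning faster than every linear wave. In homogeneous water there are no other solitary waves \cite{KLW}, and \cite{Sin} records the expectation that this is a general fact. The waves seen in the ocean, however, are strongly subcritical, and so they belong to neither part of the theory.

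The obstruction is a resonance. A subcritical wave travels at the speed of some periodic surface wave, and one expects it to radiate \cite{AG}. Small-amplitude theory accordingly produces generalized solitary waves, which have oscillatory tails \cite{SunShen,Lombardi,Wang}. At large amplitude the evidence is numerical or comes from model equations. Broadening under a free surface was computed in \cite{WP}, and fronts with ripples were studied in \cite{DI}. Fochesato, Dias, and Grimshaw \cite{FDG} found in a coupled KdV system that the tails of a flat-topped wave can vanish. Doak, Barros, and Milewski \cite{DBM22,DBM26} have computed similar waves of the second mode under a rigid lid. As for bores, monotone ones cannot exist under a free surface \cite{CWW18,Sin}. Chen, Varholm, and Wang \cite{CVW} recently classified the conjugate flows of two layers, and they point out that an existence theory for bores is open.

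In this paper we construct large-amplitude subcritical solitary waves of the exact free surface problem. They have no tails at all, and they exist for every small density contrast. We also construct bores with ripples on one side. To our knowledge these are the first existence results at large amplitude for either kind of wave.

\subsection{Governing equations}

The water lies above a flat bed $\{y=0\}$ and below a free surface $\{y=\eta(x)\}$, and it is divided into two layers by a free interface. In a frame moving with the wave speed $c$, each layer obeys
\begin{equation}\label{euler}
\left\{\begin{aligned}
u_x+v_y&=0, & (u-c)\varrho_x+v\varrho_y&=0,\\
\varrho\big((u-c)u_x+vu_y\big)&=-P_x, & \varrho\big((u-c)v_x+vv_y\big)&=-P_y-g\varrho .
\end{aligned}\right.
\end{equation}
The bed, interface, and surface are streamlines. The pressure is continuous across the interface and constant on the surface. We look for flows without horizontal stagnation, that is, with $u-c<0$.

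Far upstream the depth is $d$, the interface is at height $\hat p d$, and
\begin{equation}\label{upstream}
\varrho\to\varrho_0\big(1-\delta\, b(y/d)\big),\qquad (u-c,v)\to\big(-F\sqrt{gd}\,U(y/d),0\big)\qquad\text{as }x\to-\infty .
\end{equation}
The profiles $b$ and $U>0$ are $C^\infty$ on $[0,\hat p]$ and on $[\hat p,1]$. We take $b$ to be nondecreasing, with $b(0)=0$ and $b(1)=1$. Either profile may jump at $\hat p$, but need not. Thus $\delta$ is the \emph{density contrast} and $F$ is the \emph{Froude number}. Water at rest corresponds to $U\equiv1$ and $c=F\sqrt{gd}$. A \emph{solitary wave} is a nontrivial solution that has the same limits as $x\to+\infty$.

We describe a flow by its streamline displacement $w(q,p)$: the streamline with upstream height $pd$ has height $d(p+w(q,p))$ at $x=qd$. A flow is \emph{laminar} if $w$ does not depend on $q$. We also set
\[
\mu:=\delta/F^2 .
\]
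Letting $\delta\to0$ with $\mu$ fixed leads formally to the rigid-lid Boussinesq problem. By contrast, the critical Froude number of \cite{CWW18,Sin} stays of order one in this limit, since $F_{\rm cr}^2\to\int_0^1U^{-2}\,dp$.

\subsection{Statement of results}

We make one assumption on $b$ and $U$. It is spelled out in Section~\ref{height section}.

\smallskip
\noindent\textbf{(H)} \emph{For some $\mu_0>0$, the rigid-lid Boussinesq problem has a strictly monotone bore $W_0$ joining the background flow to a laminar flow $K_0$. Both of these flows are supercritical for the rigid-lid problem.}
\smallskip

No smallness of $W_0$ is assumed. Our main result is the following.

\begin{theorem}[Large-amplitude internal solitary waves]\label{thm:main}
Assume \textup{(H)}. There exist $\delta_0,C>0$ such that for every $\delta\in(0,\delta_0)$ and every $L>0$, the free surface problem \eqref{euler}--\eqref{upstream} has a solitary wave $(w,\mu)$ with the following properties.
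\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Localization)} The wave is even in $q$, smooth in each layer, and free of horizontal stagnation. It decays exponentially as $q\to\pm\infty$.
\item \textup{(Speed)} We have $|\mu-\mu_0|\le C\delta$. In particular, $F=\sqrt{\delta/\mu_0}\,(1+O(\delta))<F_{\rm cr}$.
\item \textup{(Amplitude and width)} There are $J\in\{2,4\}$ and points $q_1<\dots<q_J$, at least $L$ apart, with this property. On the region where $q_j$ is the nearest of them, $w$ is within $C\delta$ in $C^1$ of $W_0(q-q_j,p)$ if $j$ is odd, and of $W_0(q_j-q,p)$ if $j$ is even.
\end{enumerate}
Hence for each such $\delta$ there are infinitely many solitary waves with $\sup|w|=\sup|K_0|+O(\delta)$.
\end{theorem}

\begin{theorem}[Bores]\label{thm:bore}
Assume \textup{(H)}. For every $\delta\in(0,\delta_0)$ the free surface problem has a solution $(w,\mu)$ with $\|w-W_0\|_{C^1}+|\mu-\mu_0|\le C\delta$. It tends exponentially to $0$ as $q\to-\infty$, and to a periodic solution as $q\to+\infty$. For every $N$, this periodic solution is within $C_N\delta^N$ of a laminar flow.
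\end{theorem}

The next result shows that the theorems cover the classical two-layer model.

\begin{corollary}[Two homogeneous layers]\label{cor:two}
Let $b=0$ below $\hat p$ and $b=1$ above it.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let the water be at rest. The set $\mathcal D$ of depth ratios $\hat p$ for which \textup{(H)} holds with $\mu_0=4$ is open. For every $N>0$, some $\hat p\in\mathcal D$ has a bore with
\[
\mathcal N(W_0):=\sup\big(|\partial_qW_0|+|\log(1+\partial_pW_0)|\big)=N .
\]
For $\hat p\in\mathcal D$ and every small $\delta$, there are infinitely many solitary waves with $c^2=\frac14gd\delta\,(1+O(\delta))$ whose interface is displaced by $\big(|\frac12-\hat p|+O(\delta)\big)d$.
\item Let $U=1$ below $\hat p$ and $U=\sqrt r$ above it, where $r\in(0,1)$. Then \textup{(H)} holds along global curves of bores that come arbitrarily close to horizontal stagnation.
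\end{enumerate}
\end{corollary}

\begin{remark}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Only the wave speed is selected in Theorem~\ref{thm:main}. The profiles $b$, $U$ and the contrast $\delta$ are given.
\item We do not decide whether the ripples in Theorem~\ref{thm:bore} can vanish. Waves with $J=4$ are needed only if they do. Otherwise the solitary waves have a single flat top, which carries the ripples.
\item The threshold $\delta_0$ depends on $W_0$ and is not explicit. We also do not identify $\mathcal D$ exactly. For continuous stratifications, see \cite{LambWan} for numerical evidence related to (H).
\end{enumerate}
\end{remark}

\subsection{Plan of the paper}

Section~\ref{formulation section} recasts the problem on a fixed strip. There the free surface becomes a Robin condition whose coefficient has size $1/\delta$ and the unfavorable sign. The limit $\delta\to0$ is therefore singular. The linearized operator has a mode of wavenumber of order $1/\delta$, and neither the maximum principle nor a center manifold reduction is available.

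Section~\ref{linear section} contains the main estimate. It bounds the inverse of the linearized operator by a power of $1/\delta$, uniformly over chains of widely separated fronts. We control the surface by the interior through a Rellich--Morawetz identity, with a multiplier that is conformal along the surface. (For a related use of multipliers, see Ifrim and Tataru \cite{IT}.) We control the interior by the surface through duality with the rigid-lid problem. The first bound gains a factor of $\delta$, which closes the argument.

In Section~\ref{bore section} we build the bores. The decomposition into a core, a periodic wave, and a remainder goes back to Beale \cite{Beale}.

In Section~\ref{solitary section} we glue a bore to its mirror image, in the spirit of Lin \cite{Lin}. We choose the separation so that the ripples fit together, which is the mechanism seen in \cite{FDG}. No lower bound on the ripples is known, so we must also allow for their being absent. In that case we join two flat-topped waves and cancel the radiation of one against that of the other. This idea appears in Mielke, Holmes, and O'Reilly \cite{MHO} for ordinary differential equations and in the asymptotic analysis of Calvo and Akylas \cite{CA}.

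Appendix~\ref{appendix} records the quoted results and proves Corollary~\ref{cor:two}.

\section{Formulation}\label{formulation section}

\subsection{Height function formulation}\label{height section}

Let $R=\R\times(0,1)$. Denote its top by $T=\{p=1\}$, the interface by $I=\{p=\hat p\}$, and the layers above and below $I$ by $R^\pm$. Put
\[
f(\xi):=\frac{|\xi|^2}{2(1+\xi_2)},\qquad \kappa:=(1-\delta b)U^2,\qquad k:=\frac{\mu(1-\delta)}{\delta},
\]
and let $f_2=\partial f/\partial\xi_2$. The problem is equivalent to
\begin{equation}\label{height}
\left\{\begin{aligned}
-\nabla\cdot\big(\kappa Df(\nabla w)\big)-\mu b'w&=0&&\text{in }R^\pm,\\
-\jump{\kappa f_2(\nabla w)}-\mu\jump{b}w&=0&&\text{on }I,\\
\kappa f_2(\nabla w)-kw&=0&&\text{on }T,
\end{aligned}\right.
\end{equation}
for continuous $w$ with $w=0$ on the bed and $\inf(1+w_p)>0$. Here $\jump{\cdot}$ is the upper value minus the lower one. This is the height equation of \cite[Section 2]{Sin}, with the streamlines labeled by their upstream height. The \emph{rigid-lid problem} is \eqref{height} with $\delta=0$ and with the last condition replaced by $w=0$ on $T$.

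We write $\F(w)$, or $\F_\mu(w)$, for the left side of \eqref{height}, and $\LL_w$ for its linearization at $w$. Triples $G=(G_R,G_I,G_T)$ are paired with functions by
\[
\langle G,\varphi\rangle=\iint_RG_R\varphi+\int_IG_I\varphi+\int_TG_T\varphi .
\]
A function $G_R$ on $R$ is identified with the triple $(G_R,0,0)$. For $\varphi$ vanishing on the bed,
\[
\langle\LL_wv,\varphi\rangle=\mathfrak a_w(v,\varphi)-k\int_Tv\varphi,\qquad
\mathfrak a_w(v,\varphi):=\iint_R\A\nabla v\cdot\nabla\varphi-\mu\iint_R v\varphi\,db\,dq .
\]
The matrix $\A:=\kappa D^2f(\nabla w)$ is positive definite, and the measure $db$ includes the jump at $\hat p$. At a laminar flow $K$ the matrix $\A$ is diagonal, and we set
\[
Q_K(e):=\int_0^1\A_{22}(e')^2\,dp-\mu\int_0^1e^2\,db-k\,e(1)^2 .
\]

Hypothesis (H) means the following. The function $W_0$ solves the rigid-lid problem with $\mu=\mu_0$, and it is smooth in each layer with bounded derivatives. We have $\partial_qW_0\ne0$ in $R$, with $W_0\to0$ as $q\to-\infty$ and $W_0\to K_0$ as $q\to+\infty$. Finally, for $\delta=0$ and $\mu=\mu_0$, the infimum of $Q_K(e)/\int\A_{11}e^2\,dp$ over $H^1_0(0,1)$ is positive for both $K=0$ and $K=K_0$. We call these two infima $\lambda_-^2$ and $\lambda_+^2$, and we fix
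\[
\theta:=0.99,\qquad \sigma:=\tfrac14\min(\lambda_-,\lambda_+),\qquad\gamma:=\sigma/100 .
\]

\subsection{Flow force}

Up to a constant, the flow force is
\[
\SSS(w)(q):=\int_0^1\kappa\,\frac{w_q^2-w_p^2}{2(1+w_p)}\,dp+\frac\mu2\int_0^1w^2\,db+\frac k2w(q,1)^2 .
\]
If $\F(w)=G_R$, then differentiation gives
\begin{equation}\label{flowforce}
\frac{d}{dq}\SSS(w)=-\int_0^1G_R\,w_q\,dp .
\end{equation}
Near a laminar solution $K$,
\begin{equation}\label{Sexp}
\SSS(K+u)=\SSS(K)+\frac12\int_0^1\A_{11}u_q^2\,dp-\frac12Q_K(u)+O(\|\nabla u\|_\infty^3).
\end{equation}

The top condition can be written as $w=k^{-1}\kappa f_2(\nabla w)$, and $k^{-1}$ is smooth at $\delta=0$. Since $\lambda_+>0$, the implicit function theorem gives laminar solutions $K^+(\delta,\mu)$ that depend smoothly on $(\delta,\mu)$, with $K^+(0,\mu_0)=K_0$. Their flow force $S_+(\delta,\mu)$ is also smooth. Conservation of flow force for $W_0$ gives $S_+(0,\mu_0)=0$. Moreover
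\[
\partial_\mu S_+(0,\mu_0)=\frac12\int_0^1K_0^2\,db>0 .
\]
So we can fix $C_0$ such that, for small $\delta$,
\begin{equation}\label{Ssign}
\pm S_+(\delta,\mu_0\pm C_0\delta)\ge\delta .
\end{equation}
From now on $\delta$ is small and $|\mu-\mu_0|\le2C_0\delta$.

\subsection{Function spaces and chains of fronts}

Constants $C,c>0$ are independent of $\delta$. We write $A\pr A'$ if $A\le\delta^{-M}A'$ for an exponent $M$ that depends only on $b$, $U$, and $W_0$. Reflection is denoted by $u^\vee(q,p):=u(-q,p)$. Fix a smooth function $\chi(q)$ with $\chi=0$ for $q\le-1$ and $\chi+\chi^\vee=1$. Fix also $\zeta\in C_c^\infty((-1,1)\times(0,\hat p))$ with $\iint\zeta\,\partial_qW_0=1$.

For a smooth function $\varpi(q)$, let $X_\varpi$ consist of the continuous functions $v$ that vanish on the bed and have $e^\varpi v\in H^6(R^\pm)$. Let $Y_\varpi$ consist of the triples $G$ with $e^\varpi G\in H^4(R^\pm)\times H^{9/2}(I)\times H^{9/2}(T)$. Both norms are written $\|\cdot\|_\varpi$, and $\|\cdot\|_\gamma$ refers to a smoothing of $\varpi=\gamma|q|$. The unweighted norm on the slab over $(q-1,q+1)$ is $|\cdot|_q$, and $|\cdot|_\infty:=\sup_q|\cdot|_q$.

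In these local norms $\F$ is smooth, and its derivatives of order two and higher are bounded independently of $\delta$. All the nonlinear estimates below are instances of Taylor's theorem applied slab by slab.

A \emph{chain} is a list of points $q_1<\dots<q_J$ with $J\le4$. Let $W_{\bf q}$ be the function obtained by patching together $W_0(q-q_j,p)$ for odd $j$ and $W_0(q_j-q,p)$ for even $j$, using translates of $\chi$ at the midpoints. Let $\zeta_j$ be the corresponding translates and reflections of $\zeta$. Put $\lambda_{\bf q}(q)=\lambda_-$ if an even number of the $q_j$ lie to the left of $q$, and $\lambda_{\bf q}(q)=\lambda_+$ otherwise. A function $w$ is \emph{admissible} if, for some chain,
\[
|w-W_{\bf q}|_\infty\le\varepsilon_0\qquad\text{and}\qquad q_{j+1}-q_j\ge1/\varepsilon_0 .
\]
The small constant $\varepsilon_0$ does not depend on $\delta$.

A \emph{weight} is a function $\varpi$ with $\varpi(0)=0$ that is affine for large $|q|$ and satisfies $|\varpi'|\le\theta\lambda_{\bf q}$ at distance at least $1$ from the $q_j$. Its derivatives are required to obey fixed bounds. A weight is \emph{one-sided} if $|\varpi'|\ge\gamma/2$ everywhere. It is \emph{two-sided} if $\varpi'\operatorname{sgn}q\ge\gamma/2$ for $|q|\ge1$. For $\alpha\in\R^J$ we write
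\[
\alpha\cdot\zeta:=\sum_j\alpha_j\zeta_j,\qquad\|\alpha\|_\varpi:=\sum_je^{\varpi(q_j)}|\alpha_j| .
\]
Finally, $X_\varpi^\perp$ is the set of $v\in X_\varpi$ with $\langle\zeta_j,v\rangle=0$ for all $j$.

\section{Linearized operators}\label{linear section}

\subsection{Sturm--Liouville problems and periodic waves}

In this subsection $K$ is either $0$ or $K^+(\delta,\mu)$. Correspondingly, $\lambda_\pm$ means $\lambda_-$ or $\lambda_+$. Let $\nu_0<\nu_1<\cdots$ be the eigenvalues of $Q_K$ relative to $\int\A_{11}e^2\,dp$, under the sole constraint $e(0)=0$. Let $e_j$ be normalized eigenfunctions.

\begin{lemma}[Spectrum]\label{lem:spec}
We have $\nu_0=-\omega^2$ and $\nu_1=\lambda^2$, where $c\le\delta\omega\le C$ and $\lambda\to\lambda_\pm$ as $\delta\to0$. The function $e_1$ converges smoothly in each layer to the principal rigid-lid eigenfunction. Each Sobolev norm of $e_0$ is $\pr1$.
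\end{lemma}

\begin{proof}
The bounds on $\nu_0$ follow from the trace inequality and a test function supported in a layer of width comparable to $\delta$ at $p=1$. The equation then bounds the derivatives of $e_0$. Requiring $e(1)=0$ is a single constraint, so $\nu_1$ is at least the lowest Dirichlet eigenvalue. Lastly, shoot from the bed and impose $e=k^{-1}\A_{22}e'$ at $p=1$. This is a regular perturbation of the Dirichlet problem for bounded $\nu$, which gives the convergence of $\nu_1$ and $e_1$.
\end{proof}

The only roots of $\xi^2+\nu_j=0$ with $|\im\xi|<\lambda$ are therefore $\xi=\pm\omega$. The Fourier transform in $q$ gives the following standard consequence. Let $\gamma_1,\gamma_2\in(0,\lambda)$. If $u$ grows at rate $\gamma_1$ and $\LL_Ku$ decays at rate $\gamma_2$ as $q\to+\infty$, in the sense of the spaces above, then
\begin{equation}\label{asymp}
u=\re(Be^{i\omega q})e_0+(\text{a remainder decaying at rate }\gamma_2)\qquad\text{for some }B\in\C .
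\end{equation}

We will use the compactly supported function
\[
\Gamma:=\LL_K(\chi e^{i\omega q}e_0)=-(\chi''+2i\omega\chi')e^{i\omega q}\A_{11}e_0 .
\]
Its real part is odd in $q$ and its imaginary part is even. Direct integration gives
\begin{equation}\label{Gamma}
\langle\re(\beta\Gamma),e^{-i\omega q}e_0\rangle=-i\omega\beta\qquad\text{for }\beta\in\C .
\end{equation}

\begin{lemma}[Periodic waves]\label{lem:per}
There is an exponent $M_0$ such that, for $B\in\C$ with $|B|\le\delta^{M_0}$, equation \eqref{height} has a solution $K+\Pi_B$ of period $2\pi/\Omega$. It satisfies
\[
|\Omega-\omega|\pr|B|,\qquad|\Pi_B-\re(Be^{i\Omega q})e_0|_\infty\pr|B|^2,\qquad
\big|\SSS(K+\Pi_B)-\SSS(K)-\tfrac12\omega^2|B|^2\big|\pr|B|^3 .
\]
Moreover $|\Pi_B-\Pi_{B'}|_q\pr(1+|q|)|B-B'|$. On bounded intervals of $q$, the map $B\mapsto\Pi_B-\re(Be^{i\omega q})e_0$ has Lipschitz constant $\pr|B|$.
\end{lemma}

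\begin{proof}
Put $\tau=\Omega q$. For real $B$ we seek $\Pi_B=B(e_0\cos\tau+y)$, where $y\in H^7$ is even and $2\pi$-periodic in $\tau$ and orthogonal to $e_0\cos\tau$. Divide the equation by $B$ and linearize in $(y,\Omega)$ at $B=0$. The numbers $\nu_j+n^2\omega^2$ have modulus at least $c$ unless $(j,n)=(0,\pm1)$, and the derivative in $\Omega$ covers that one mode. So the linearization has an inverse of norm $\pr1$.

The contraction principle now gives $(y,\Omega)$, with Lipschitz constant $\pr1$ in $B$. Complex $B$ are reached by translating in $\tau$. The formula for the flow force follows from \eqref{Sexp}.
\end{proof}

\subsection{The rigid-lid problem}

Let $w$ be admissible, and let $\varpi$ be Lipschitz with $|\varpi'|\le\theta\lambda_{\bf q}$ at distance at least $1$ from the $q_j$. If $\varepsilon_0$ and $\delta$ are small, there is a fixed $r_0$ such that all $u\in H^1_0(R)$ obey the Agmon inequality
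\begin{equation}\label{agmon}
\mathfrak a_w(e^{-\varpi}u,e^\varpi u)=\mathfrak a_w(u,u)-\iint\A_{11}(\varpi')^2u^2\ge c\|u\|_{H^1}^2-C\sum_j\|u\|^2_{L^2(|q-q_j|<r_0)} .
\end{equation}
Indeed, this holds on each vertical section. Far from the fronts it follows from the definition of $\lambda_\pm$, and near them from ellipticity and the trace inequality. For $w=W_0$ and $\delta=0$, we may replace $\theta$ by any number less than $1$.

\begin{lemma}[Properties of the bore]\label{lem:bore}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $\theta'<1$, all derivatives of $W_0-\chi K_0$ are $O(e^{-\theta'\lambda_\pm|q|})$ as $q\to\pm\infty$.
\item Let $z$ solve the rigid-lid problem linearized at $W_0$, with $e^{-\theta\lambda_{\bf q}|q|}z\in H^1_0(R)$. Then $z$ is a multiple of $\partial_qW_0$.
\item Let $e_1$ be the principal rigid-lid eigenfunction at $K=0$. As $q\to-\infty$,
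\[
y(q):=\int_0^1U^2W_0e_1\,dp=C_*e^{\lambda_-q}+O(e^{2\theta\lambda_-q}),\qquad\text{with }C_*\ne0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be as in (b). Take $\varpi_n=\theta\lambda_{\bf q}|q|$ for $|q|\le n$, and let it decrease at the same rates for $|q|>n$. Applying \eqref{agmon} to $u=e^{\varpi_n}z$ and sending $n\to\infty$ shows that $e^{\theta\lambda_{\bf q}|q|}z\in H^1$. The same argument with $\theta'$ in place of $\theta$ applies to $\phi:=\partial_qW_0$. Together with elliptic regularity, this proves (a).

Since $\phi$ does not vanish in $R$, every compactly supported $u$ satisfies
\[
\mathfrak a_{W_0}(u,u)=\iint\phi^2\A\nabla(u/\phi)\cdot\nabla(u/\phi).
\]
By density and Fatou's lemma, the right side vanishes for $u=z$. This proves (b).

Testing the equation against $e_1$ gives $y''-\lambda_-^2y=O(|W_0|_q^2)$, which yields the expansion in (c). Suppose that $C_*=0$. Then $y=O(e^{sq})$ for some $s>\lambda_-$. Now $W_0$ has one sign and $|e_1|\ge cp(1-p)$. Interpolating with the bounded higher derivatives of $W_0$ therefore gives $|W_0|_q=O(e^{3sq/4})$, and the differential equation improves the bound on $y$ to $O(e^{3sq/2})$. By iteration, $W_0$ decays faster than every exponential. But $|W_0|$ is a positive solution of a uniformly elliptic linear equation in $R^-$, so this contradicts Harnack's inequality along a line $p=\text{const}$.
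\end{proof}

\begin{lemma}[Rigid-lid invertibility]\label{lem:dir}
Let $w$ be admissible and let $\varpi$ be a weight. Given $e^\varpi G\in L^2(R)$ and $t\in\R^J$, there is a unique pair $(z,a)$ with $e^\varpi z\in H_0^1(R)$ such that
\[
\mathfrak a_w(z,\varphi)=\langle G+a\cdot\zeta,\varphi\rangle\quad\text{for all }\varphi\in C_c^\infty(R),\qquad\langle\zeta_j,z\rangle=t_j .
\]
It satisfies $\|e^\varpi z\|_{H^2(R^\pm)}+\|a\|_\varpi\le C(\|e^\varpi G\|_{L^2}+\|t\|_\varpi)$.
\end{lemma}

\begin{proof}
By \eqref{agmon} the problem is a compact perturbation of an invertible one. In view of elliptic regularity, it suffices to prove the estimate with $H^1$ in place of $H^2$.

Suppose it fails along a sequence with $\varepsilon_0,\delta\to0$. Normalize so that $\|e^\varpi z\|_{H^1}+\|a\|_\varpi=1$ while the data tend to zero. By \eqref{agmon}, for some $j$ either $e^{\varpi(q_j)}a_j$ or the $L^2$ norm of $e^\varpi z$ near $q_j$ stays away from zero along a subsequence. Translate $q_j$ to the origin, reflect if $j$ is even, and multiply by $e^{\varpi(q_j)}$. In the limit we obtain $(z,a)\ne0$ with
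\[
\mathfrak a_{W_0}(z,\cdot)=a\langle\zeta,\cdot\rangle,\qquad\langle\zeta,z\rangle=0,\qquad e^{-\theta\lambda_{\bf q}|q|}z\in H^1_0 .
\]
Lemma~\ref{lem:bore}(a) allows us to test against $\partial_qW_0$, which gives $a=0$. Lemma~\ref{lem:bore}(b) and the constraint then give $z=0$, a contradiction.
\end{proof}

\subsection{Invertibility with a free surface}

The following estimate is the basis of the paper.

\begin{prop}[Uniform estimate]\label{prop:est}
Let $w$ be admissible and let $\varpi$ be a one-sided or two-sided weight. For all $(v,\alpha)\in X_\varpi^\perp\times\R^J$,
\begin{equation}\label{mainest}
\|v\|_\varpi+\|\alpha\|_\varpi\pr\|\LL_wv-\alpha\cdot\zeta\|_\varpi .
\end{equation}
If $\varpi$ is one-sided, then $(v,\alpha)\mapsto\LL_wv-\alpha\cdot\zeta$ maps $X_\varpi^\perp\times\R^J$ onto $Y_\varpi$.
\end{prop}

\begin{proof}
Write $G=\LL_wv-\alpha\cdot\zeta$, and set
\[
N_R:=\|e^\varpi v\|_{L^2(R)}+\|\alpha\|_\varpi,\qquad N_T:=\|e^\varpi v\|_{L^2(T)} .
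\]
We use the elliptic estimates for the conormal transmission problem, moving the term $kv$ to the right side and interpolating. This gives
\begin{equation}\label{reg}
\|v\|_\varpi\pr N_R+\|G\|_\varpi .
\end{equation}

\emph{Step 1: the surface controls the interior.} Apply Lemma~\ref{lem:dir} with the weight $-\varpi$, right side $e^{2\varpi}v$, and $t_j=-e^{2\varpi(q_j)}\alpha_j$. The solution has $\|e^{-\varpi}z\|_{H^2(R^\pm)}\le CN_R$. Since $z=0$ on $T$ and $\langle\zeta_j,v\rangle=0$, Green's identity reads
\[
\iint e^{2\varpi}v^2+\sum_je^{2\varpi(q_j)}\alpha_j^2=\langle G,z\rangle-\int_T(\A\nabla z)_2\,v .
\]
Therefore
\begin{equation}\label{step1}
N_R\le C(N_T+\|G\|_\varpi).
\end{equation}

\emph{Step 2: the interior controls the surface.} Because $\varpi$ is one-sided or two-sided, $e^{2\varpi}$ has a primitive $r$ with $|r|\le Ce^{2\varpi}$. Let $\xi(p)$ be a cutoff that is supported in $p>\hat p$ and equals $1$ near $p=1$. Put $\Delta(q):=\sqrt{\det\A(q,1)}$. We use the multiplier $\mathcal Mv:=X\cdot\nabla v+nv$, where
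\[
X:=\xi(p)\big((\Delta r,0)+(p-1)Z(q)\big),\qquad n:=\xi(p)\,n_0(q),
\]
and where $Z(q)\in\R^2$ and $n_0(q)\in\R$ are to be chosen. Note that $X$ is tangent to $T$, and that $\A\in C^3$ in the upper layer.

On the support of $\xi$ we have $-\nabla\cdot(\A\nabla v)=G_R+\mu b'v$, and on $T$ we have $(\A\nabla v)_2=kv+G_T$. Integrating by parts,
\begin{equation}\label{rellich}
k\int_T\Big(\frac{(\Delta r)'}2-n_0\Big)v^2=\iint(G_R+\mu b'v)\mathcal Mv+\int_TG_T\mathcal Mv-\iint\big(\mathsf M\nabla v\cdot\nabla v+v\,\A\nabla v\cdot\nabla n\big),
\end{equation}
where
\[
\mathsf M:=\sym(DX\,\A)-\tfrac12(\nabla\cdot X)\A-\tfrac12(X\cdot\nabla)\A+n\A .
\]

We claim that $(Z,n_0)$ can be chosen so that $\mathsf M=0$ on $T$. There $(Z,n_0)$ enters $\mathsf M$ through the linear map
\[
(Z,n_0)\longmapsto\sym(Z\otimes\A\mathbf e_2)+(n_0-\tfrac12Z_2)\A .
\]
The first term has nonpositive determinant, while $\A$ is definite. So this map is injective, and hence it is a bijection onto the symmetric matrices. This proves the claim. Taking the trace of $\A^{-1}\mathsf M=0$ shows that $n_0=\frac12r\Delta'$. The left side of \eqref{rellich} is therefore
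\[
\frac k2\int_T\Delta\,e^{2\varpi}v^2\ge ckN_T^2 .
\]

Now consider the right side. The terms containing $G$ are at most $C\|G\|_\varpi\|v\|_\varpi$. The terms containing $v\nabla v$ are at most $C(N_R^2+N_T^2)$, after one more integration by parts. Since $\mathsf M$ vanishes on $T$, we have $|\mathsf M|\le C(1-p)e^{2\varpi}$. Let $\xi_1\ge0$ be a cutoff that is supported in $p>\hat p$ and equals $1$ on the support of $\xi$. Testing the equation against $(1-p)\xi_1e^{2\varpi}v$, which vanishes on $T$, gives
\[
\iint(1-p)\xi_1e^{2\varpi}|\nabla v|^2\le C\big(N_R^2+N_T^2+\|G\|_\varpi\|v\|_\varpi\big).
\]
As $k\ge c/\delta$, we conclude that
\begin{equation}\label{step2}
N_T^2\le C\delta\big(N_R^2+\|G\|_\varpi\|v\|_\varpi\big).
\end{equation}

\emph{Step 3.} Insert \eqref{step2} into \eqref{step1} and absorb the term $C\delta N_R^2$. Then \eqref{reg} gives $N_R^2\pr\|G\|_\varpi(N_R+\|G\|_\varpi)$, and \eqref{mainest} follows.

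The same proof works with $H^2$ in place of $H^6$. The adjoint problem, including the constraints, is the same problem with the weight $-\varpi$. If $\varpi$ is one-sided, then so is $-\varpi$, and hence the cokernel is trivial. Elliptic regularity then gives surjectivity onto $Y_\varpi$.
\end{proof}

For a two-sided weight, the oscillatory mode creates a cokernel. We fill it using $\Gamma$.

\begin{prop}[Invertibility]\label{prop:inv}
There is an exponent $M_1$ with the following property. Let $w$ be admissible and let $\varpi$ be two-sided. Suppose that the interval $|q|\le M_1\log(1/\delta)$ contains no $q_j$, and that $|w-K|_q\le\delta^{M_1}$ there, where $K$ is $0$ or $K^+(\delta,\mu)$. Then
\[
X_\varpi^\perp\times\R^J\times\C\to Y_\varpi,\qquad(v,\alpha,\beta)\mapsto\LL_wv-\alpha\cdot\zeta-\re(\beta\Gamma)
\]
is an isomorphism, and its inverse has norm $\pr1$.
\end{prop}

\begin{proof}
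Call the image $G$, and pair it with $\psi=e^{-i\omega q}e_0$. Since $v$ decays, $\langle\LL_Kv,\psi\rangle=0$. So \eqref{Gamma} gives
\[
i\omega\beta=\langle G+\alpha\cdot\zeta-(\LL_w-\LL_K)v,\psi\rangle .
\]
Near the origin $w-K$ is small, and elsewhere the weight is large. Hence
\[
|\beta|\pr\|G\|_\varpi+(\delta^{M_1}+\delta^{\gamma M_1/4})(\|v\|_\varpi+\|\alpha\|_\varpi).
\]
By \eqref{mainest}, we also have $\|v\|_\varpi+\|\alpha\|_\varpi\pr\|G\|_\varpi+|\beta|$. The exponents hidden in these two bounds do not depend on $M_1$. For large $M_1$ they therefore combine to give the estimate for the inverse.

It remains to prove surjectivity. By the method of continuity, we may assume that $w$ is exactly $0$ or $K^+$ for large positive $q$. Choose a one-sided weight that has slope $-\gamma/2$ for $q\ge0$ and differs from $\varpi$ by a bounded amount for $q\le0$. Given $G\in Y_\varpi$, Proposition~\ref{prop:est} solves $\LL_wv-\alpha\cdot\zeta=G$ in this weight. By \eqref{asymp}, the solution lies in $X_\varpi$ provided that one complex number vanishes. So the range of $(v,\alpha)\mapsto\LL_wv-\alpha\cdot\zeta$ has real codimension at most two. Since the full map is injective, it is onto.
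\end{proof}

\section{Existence theory for bores}\label{bore section}

\subsection{Solutions with a ripple on one side}

We first show that an approximate solution can be corrected, at the price of a downstream ripple and a forcing term $\alpha\cdot\zeta$. Consider a chain with $J\in\{1,2\}$ and
\[
q_J=-D,\qquad D:=M_2\log(1/\delta),
\]
where $M_2$ is a large constant. If $J=1$, put $K=K^+(\delta,\mu)$ and $\lambda_*=\lambda_+$. If $J=2$, put $K=0$ and $\lambda_*=\lambda_-$. Let $\varpi$ be a two-sided weight with $|\varpi'|\ge\gamma$ for $|q|\ge1$ and with slope $\theta\lambda_*$ for $q\ge1$.

\begin{prop}[Correction]\label{prop:corr}
There are constants $M_2$ and $M_3$ with the following property. Let $V$ be admissible, and suppose that the $H^6$ norm of $e^{\theta\lambda_*(q+D)}(V-K)$ on $\{q>-D\}$ is at most $C$. Suppose also that, for some $\alpha^0\in\R^J$,
\[
\epsilon:=\|\F(V)-\alpha^0\cdot\zeta\|_\varpi\le\delta^{2M_3}.
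\]
Then there is a unique $(v,\alpha,B)\in X_\varpi^\perp\times\R^J\times\C$ in the ball $\|v\|_\varpi+\|\alpha-\alpha^0\|_\varpi+|B|\le\delta^{M_3}$ such that
\[
u:=V+\chi\Pi_B+v\qquad\text{solves}\qquad\F(u)=\alpha\cdot\zeta .
\]
It satisfies $\|v\|_\varpi+\|\alpha-\alpha^0\|_\varpi+|B|\pr\epsilon$.
\end{prop}

\begin{proof}
The equation can be written as
\[
\LL_Vv-(\alpha-\alpha^0)\cdot\zeta+\re(B\Gamma)=-\big(\F(V)-\alpha^0\cdot\zeta\big)-N_1-N_2-N_3,
\]
where
\begin{align*}
N_1&:=\F(V+\chi\Pi_B+v)-\F(V+\chi\Pi_B)-\LL_Vv,\\
N_2&:=\F(V+\chi\Pi_B)-\F(V)-\F(K+\chi\Pi_B),\\
N_3&:=\F(K+\chi\Pi_B)-\re(B\Gamma).
\end{align*}
Since $\F(K)=0$, the term $N_2$ is a mixed second difference in $V-K$ and $\chi\Pi_B$. The term $N_3$ is supported in $|q|\le1$. Thus
\[
\|N_1\|_\varpi\pr(|B|+\|v\|_\varpi)\|v\|_\varpi,\qquad\|N_2\|_\varpi\pr e^{-\theta\lambda_*D}|B|,\qquad\|N_3\|_\varpi\pr|B|^2 .
\]
For large $M_2$, Proposition~\ref{prop:inv} applies at $V$. For large $M_2$ and $M_3$, the resulting fixed point map sends the ball into itself.

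Differences in $B$ produce the factor $1+|q|$ of Lemma~\ref{lem:per}. This factor is absorbed if we measure differences in the weight $\varpi/2$, which is also two-sided. In that norm the Lipschitz constant of the map is $\pr\delta^{M_3}+e^{-\theta\lambda_*D}$, so the map is a contraction. The ball is weakly compact, and hence it is complete in the weaker norm. The estimate for the fixed point follows from the three bounds above.
\end{proof}

\begin{remark}\label{rem:cont}
If $\mu$, the chain, and $V$ vary continuously, then so do $\alpha$, $B$, and $v$, the last in $H^5_{\rm loc}$. Indeed, any weak limit of solutions is a solution in the limiting ball, and uniqueness identifies it. The same argument applies to Proposition~\ref{prop:double} below.
\end{remark}

\subsection{Construction of the bore}

Take $J=1$. For the moment place the front at $q=0$, and let $\varpi_0$ be a smoothing of $\theta\lambda_{\bf q}|q|$. Put $V_0:=W_0+\chi(K^+-K_0)$.

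We define $V_n$ and $\alpha_n$ recursively. They solve the first two equations of \eqref{height}, with the forcing $\alpha_n\zeta$ in the first, together with
\[
V_n=k^{-1}\kappa f_2(\nabla V_{n-1})\quad\text{on }T,\qquad\langle\zeta,V_n-V_0\rangle=0 .
\]
Because $K^+$ solves the free surface problem, the data for $V_n-V_0$ decay and have size $O(\delta)$ in the weight $\varpi_0$. So each step can be solved by the implicit function theorem, using Lemma~\ref{lem:dir} and elliptic regularity. Each step loses one derivative and gains a factor $k^{-1}=O(\delta)$ in the difference of consecutive iterates. Starting from a sufficiently high Sobolev space, we get
\[
\|V_n-V_{n-1}\|_{\varpi_0}+|\alpha_n-\alpha_{n-1}|\le C_n\delta^n,\qquad\alpha_0:=0,
\]
for $\delta$ small depending on $n$. The only residual is $\kappa f_2(\nabla V_n)-\kappa f_2(\nabla V_{n-1})$ on $T$. Therefore
\[
\|\F(V_n)-\alpha_n\zeta\|_{\varpi_0}\le C_n\delta^n .
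\]

Now move the front to $q=-D$, and let $\varpi$ be the two-sided weight with $|\varpi'|=\theta\lambda_{\bf q}$, smoothed at the corners. It differs from the translate of $\varpi_0$ by $O(D)$, so the two norms are equivalent up to a power of $\delta$. Fix a large $n$ and apply Proposition~\ref{prop:corr} to $V_n$. For every $\mu$ we obtain
\begin{equation}\label{family}
u_\mu=V_n+\chi\Pi_{B(\mu)}+v,\qquad\F(u_\mu)=\alpha(\mu)\zeta_1,
\end{equation}
where $v$ is $O(\delta)$ in the translate of the weight $\varpi_0$. For $N>n$ and small $\delta$, the solution obtained from $V_N$ lies in the uniqueness ball around $V_n$. It is therefore the same solution, and so
\begin{equation}\label{Bsmall}
|B(\mu)|\le C_N\delta^N\qquad\text{for every }N.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:bore}]
Integrate \eqref{flowforce} over $\R$, and use Lemma~\ref{lem:per} and \eqref{Bsmall}. This gives
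\[
-\alpha(\mu)(1+O(\delta))=\SSS(K^++\Pi_B)=S_+(\delta,\mu)+O(\delta^2).
\]
By \eqref{Ssign}, the continuous function $\alpha$ has opposite signs at $\mu_0\pm C_0\delta$. Hence the compact set
\[
\mathcal Z:=\{\mu:\ |\mu-\mu_0|\le C_0\delta,\ \alpha(\mu)=0\}
\]
is nonempty. For $\mu\in\mathcal Z$, a translate of $u_\mu$ is the desired bore.
\end{proof}

\section{Existence theory for solitary waves}\label{solitary section}

\subsection{Gluing a wave to its reflection}

Let $u$ be given by Proposition~\ref{prop:corr}, and put $\tilde u:=u-K-\chi\Pi_B$. In both of our applications,
\begin{equation}\label{decay}
|\tilde u|_q\le Ce^{-\theta\lambda_*(q-q_J)}\qquad\text{for }q\ge q_J,
\end{equation}
with $C$ independent of $\delta$. Translate $u$ so that $q_J=-\ell$, where $\ell$ is large, and let $\rho$ be the translate of $\chi\Pi_B$. The phase of $\rho$ at the origin is
\[
\Theta:=\Omega(\ell-D)+\arg B .
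\]
Define the even function
\[
w^\flat:=K+\tilde u+\tilde u^\vee+(1-\chi)\rho+\chi\rho^\vee .
\]
It equals $u+\tilde u^\vee$ for $q\le-1$, and it decays as $q\to\pm\infty$. It is admissible for the symmetric chain with $2J$ fronts. We extend $\alpha$ symmetrically to that chain, and we allow $\mu$ to be shifted by a small amount $m$.

\begin{prop}[Gluing]\label{prop:double}
Suppose that $\ell$ is large depending on $\delta$, and that
\[
E:=|B|^2+e^{-(2\theta\lambda_*-\gamma)\ell}+|m|e^{\gamma|q_1|}
\]
is less than a sufficiently high power of $\delta$. Then there are an even function $w=w^\flat+v$, a symmetric vector $\tilde\alpha\in\R^{2J}$, and $\beta\in\R$ such that
\[
\F_{\mu+m}(w)=\tilde\alpha\cdot\zeta+\beta\im\Gamma,\qquad
\|v\|_\gamma+\|\tilde\alpha-\alpha\|_\gamma+\big|\beta-2|B|\sin\Theta\big|\pr E .
\]
They depend continuously on the parameters.
\end{prop}

\begin{proof}
We first estimate the residual of $w^\flat$. For $q\ge-2$, both $K+\rho$ and $K+\rho+\tilde u$ are exact solutions. Hence $|\LL_K\tilde u|_q\pr(|B|+|\tilde u|_q)|\tilde u|_q$ there. On $q\le-1$, this and \eqref{decay} give
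\[
|\F(w^\flat)-\alpha\cdot\zeta|_q\pr\big(|B|+|u-K|_q+|\tilde u^\vee|_q\big)|\tilde u^\vee|_q
\pr|B|e^{-\theta\lambda_*(\ell+|q|)}+e^{-\theta\lambda_*\max(2\ell,\,\ell+|q|)} .
\]
Near the origin, Lemma~\ref{lem:per} shows that
\[
(1-\chi)\rho+\chi\rho^\vee=|B|\big(\cos\Theta\cos\omega q+(2\chi-1)\sin\Theta\sin\omega q\big)e_0
\]
up to an error $\pr|B|^2$. The image of the right side under $\LL_K$ is $2|B|\sin\Theta\,\im\Gamma$. Finally, $\F_\mu$ is affine in $\mu$, and $\|w^\flat\|_\gamma\pr e^{\gamma|q_1|}$. Altogether,
\[
\big\|\F_{\mu+m}(w^\flat)-\alpha\cdot\zeta-2|B|\sin\Theta\,\im\Gamma\big\|_\gamma\pr E .
\]

Now apply Proposition~\ref{prop:inv} at $w^\flat$, with the weight $\gamma|q|$. The remaining terms are quadratic in $v$ or proportional to $mv$, so the contraction principle gives a unique small correction with $v\in X^\perp_\varpi$. By uniqueness the correction is even. Its forcing at the origin is therefore a multiple of $\im\Gamma$.
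\end{proof}

To obtain a solitary wave we must make $\tilde\alpha$ and $\beta$ vanish. Suppose that $B\ne0$ and that $\beta=2|B|(\sin\Theta+\varepsilon)$ with $|\varepsilon|\le\frac12$. For an integer $n$, define
\begin{equation}\label{Phi}
\Phi_n:=\Theta-n\pi+(-1)^n\arcsin\varepsilon .
\end{equation}
Then $\Phi_n=0$ implies $\beta=0$.

\subsection{Bores with ripples}

\begin{prop}\label{prop:case1}
If $B(\mu)\ne0$ for all $\mu\in\mathcal Z$, then there are solitary waves as in Theorem~\ref{thm:main} with $J=2$.
\end{prop}

\begin{proof}
Cover $\mathcal Z$ by finitely many disjoint closed intervals on which $B\neq0$ and whose endpoints are not in $\mathcal Z$. On one of them, say $[\mu_1,\mu_2]$, the function $\alpha$ has opposite signs at the two ends. Choose a continuous branch of $\arg B$ there.

Apply Proposition~\ref{prop:double} to the family \eqref{family}, with $m=0$ and $\ell\ge\ell_1$. If $\ell_1$ is large, then $\tilde\alpha_1=\alpha(\mu)+O(e^{-\gamma\ell})$ has opposite signs at $\mu_1$ and $\mu_2$. Moreover
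\[
|\varepsilon|\pr E/|B|=|B|+e^{-(2\theta\lambda_+-\gamma)\ell}/|B| .
\]
So $|\varepsilon|\le\frac12$, by \eqref{Bsmall} and the positive lower bound for $|B|$ on the interval.

Choose $n$ so large that $\Phi_n<0$ at $\ell=\ell_1$. Then choose $\ell_2$ so large that $\Phi_n>0$ at $\ell=\ell_2$. By the Poincar\'e--Miranda theorem, $(\tilde\alpha_1,\Phi_n)$ has a zero in $[\mu_1,\mu_2]\times[\ell_1,\ell_2]$. At that point $\F(w)=0$. The fronts are at least $2\ell_1$ apart, and $\ell_1$ can be arbitrarily large.
\end{proof}

\subsection{Bores without ripples}

Suppose now that $B(\mu_*)=0$ for some $\mu_*\in\mathcal Z$. Let $W$ be the corresponding solution, with its front at $q=0$. It is an exact bore from $0$ to $K^+(\delta,\mu_*)$, so $S_+(\delta,\mu_*)=0$. It approaches its limits at the rates $\theta\lambda_\pm$, with constants independent of $\delta$. Let $\omega_\mp$ be the wavenumbers of Lemma~\ref{lem:spec} at its upstream and downstream limits.

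In this subsection $\delta$ is fixed. The constants in $\lesssim$ and $O(\cdot)$ may depend on $\delta$, and $o(1)$ refers to the limit $L\to\infty$.

Let $q_1=-D-L$ and $q_2=-D$. Define $V_L$ by patching $W(q-q_1,p)$ to $W(q_2-q,p)$, symmetrically about the midpoint. Let $\varpi$ have slope $-\gamma$ for $q\le-1$ and slope $\theta\lambda_-$ for $q\ge1$. If $|\mu-\mu_*|\le e^{-\sigma L}$, then $\|\F_\mu(V_L)\|_\varpi\lesssim e^{(\gamma-\sigma)L}$. For large $L$, Proposition~\ref{prop:corr} therefore gives
\begin{equation}\label{pulse}
u=V_L+\chi\Pi_B+v,\qquad\F_\mu(u)=\alpha_1\zeta_1+\alpha_2\zeta_2,\qquad\|v\|_\varpi+|B|\lesssim e^{-0.99\sigma L}.
\end{equation}
This solution depends continuously on $(L,\mu)$, and it satisfies \eqref{decay} when $L$ is large.

We evaluate the flow force at the midpoint, using \eqref{flowforce} and \eqref{Sexp}. The result is that $-\alpha_1$ is a positive multiple of $S_+(\delta,\mu)+O(e^{-1.9\sigma L})$. Since $\partial_\mu S_+>0$,
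\begin{equation}\label{alphasign}
\alpha_1\text{ has opposite signs at }\mu=\mu_*\pm e^{-\sigma L}.
\end{equation}
Evaluating the flow force at $+\infty$ gives $|\alpha_2|\lesssim|\alpha_1|+|B|^2$.

We know nothing about the size of $B$. Reflection symmetry, however, determines its argument.

\begin{lemma}[Phase of the ripple]\label{lem:phase}
There is a continuous function $\vartheta(L)=\frac12\omega_+L+O(1)$ with the following property. Suppose that $|\alpha_1|\le|B|^2$ in \eqref{pulse}. If $B=0$, then $u$ is a solitary wave that is even about its midpoint. If $B\ne0$, then $\arg B=\vartheta(L)+o(1)$ modulo $\pi$.
\end{lemma}

\begin{proof}
\emph{Step 1: linear waves on the bore.} Given $a\in\C$, apply Proposition~\ref{prop:est} at $W$ with the one-sided weight $-\gamma q$. We obtain
\[
\psi_a=(1-\chi)\re(ae^{i\omega_-q})e_0+O(e^{\gamma q})
\]
such that $\LL_W\psi_a$ is a multiple of $\zeta$. Pairing with $W_q$, which decays and lies in the kernel, shows that the multiple is zero. By \eqref{asymp},
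\[
\psi_a=\re\big((\mathcal Ta)e^{i\omega_+q}\big)e_0+O(e^{-3\sigma q})\qquad\text{as }q\to+\infty,
\]
where $\mathcal T\colon\C\to\C$ is real linear. Consider the Wronskian
\[
\mathcal W(\psi,\psi'):=\int_0^1\big(\psi\,(\A\nabla\psi')_1-\psi'\,(\A\nabla\psi)_1\big)\,dp .
\]
It is independent of $q$ for two solutions of $\LL_W\psi=0$. Comparing its values at $\pm\infty$ gives
\[
\omega_-\im(\bar aa')=\omega_+\im(\overline{\mathcal Ta}\,\mathcal Ta'),
\]
so $\det\mathcal T>0$. Let $a(L)$ be the unit vector in the direction of $\mathcal T^{-1}(ie^{-i\omega_+L/2})$. Since $\mathcal T$ preserves orientation, a continuous branch of $\arg a(L)$ equals $-\frac12\omega_+L+O(1)$. We set $\vartheta(L):=\omega_-D-\arg a(L)$.

\emph{Step 2: the odd part of $u$.} Move the origin to the midpoint, so that $V_L$ is even and the fronts are at $\pm L/2$. Let $\rho$ be the translate of $\chi\Pi_B$, and put $z:=v-v^\vee$. Then $\langle\zeta_j,z\rangle=0$ for $j=1,2$. Subtracting the equations for $u$ and $u^\vee$ gives
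\begin{align*}
\LL_{V_L}z-(\alpha_1-\alpha_2)(\zeta_1-\zeta_2)
={}&-\big[\F(V_L+\rho+v)-\F(V_L+\rho+v^\vee)-\LL_{V_L}z\big]\\
&-\big[\F(V_L+v^\vee+\rho)-\F(V_L+v^\vee+\rho^\vee)\big].
\end{align*}
In the norm $\|\cdot\|_\gamma$, the first bracket is $o(1)\|z\|_\gamma$. The second is $O(e^{\gamma L/2}|B|)$, because $\Pi_B$ is an exact solution and $V_L+v^\vee$ decays. So \eqref{mainest} yields
\begin{equation}\label{zest}
\|z\|_\gamma\lesssim e^{\gamma L/2}|B| .
\end{equation}
If $B=0$, then $z=0$ and $\alpha_1=\alpha_2=0$. This proves the first claim.

\emph{Step 3: comparison.} Let $B\ne0$, and put $h:=u-u^\vee=\rho-\rho^\vee+z$. Translate $W$ and $\psi:=\psi_{a(L)}$ so that the front is at $-L/2$. On $q\le0$, both $u$ and $u^\vee$ are within $O(e^{-0.99\sigma L})$ of $W$. By \eqref{zest}, it follows that
\[
|\LL_Wh|_q\lesssim|B|^2+e^{-0.98\sigma L}|B|\qquad\text{for }q\le0 .
\]
Since $\psi$ is bounded, $\mathcal W(\psi,h)$ changes by $o(|B|)$ between $q=-L$ and $q=0$.

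At $q=0$ we have $h=0$, and our choice of $a(L)$ gives $\psi=O(e^{-\sigma L})$. So $\mathcal W(\psi,h)=o(|B|)$ there.

Near $q=-L$, \eqref{zest} gives $z=o(|B|)$. Also $L|\Omega-\omega_-|=o(1)$. Hence, near $q=-L$,
\[
h=-\re\big(\bar Be^{i\omega_-D}e^{i\omega_-(q+L/2)}\big)e_0+o(|B|).
\]
Evaluating the Wronskian there, we obtain $\im\big(\overline{a(L)}\,\bar Be^{i\omega_-D}\big)=o(|B|)$. This is the second claim.
\end{proof}

Next we need a lower bound for the decaying part of $u$. Let $\lambda$, $\omega$, $e_0$, and $e_1$ refer to $K=0$ and the parameter $\mu$. We may assume that $0.98\lambda\le\theta\lambda_-<\lambda$.

\begin{lemma}[Tail]\label{lem:tail}
Put $x=q-q_2$ and $y_j(x):=\int_0^1\A_{11}\tilde u\,e_j\,dp$. If $\delta_0$ is small and $L$ is large, there is a number $C_L$ with $|C_L|\ge c$ such that
\[
|y_1-C_Le^{-\lambda x}|+|y_0|+|y_0'|\lesssim e^{-2\theta\lambda_-x}+|B|e^{-\theta\lambda_-x}\qquad\text{for }x\ge1 .
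\]
\end{lemma}

\begin{proof}
Testing the equation against $e_j$ gives $-y_j''+\nu_jy_j=N_j+N_j'$ for $x\ge1$. Here $N_j$ comes from the terms that are nonlinear in $\tilde u$ alone, and $N_j'$ collects those involving $\Pi_B$. By \eqref{decay},
\[
N_j=O(e^{-2\theta\lambda_-x}),\qquad N_j'=O(|B|e^{-\theta\lambda_-x}).
\]
Since the $y_j$ decay, variation of constants gives the stated bounds for some $C_L$.

By Lemma~\ref{lem:spec}, the constant in the bound for $N_1$ is independent of $\delta$. Hence
\[
|y_1(x)-C_Le^{-\lambda x}|\le Ce^{-2\theta\lambda_-x}+O(|B|),
\]
with $C$ independent of $\delta$. Fix a large $x$. For small $\delta$ and large $L$, the value $y_1(x)$ is close to the value $y(-x)$ in Lemma~\ref{lem:bore}(c). So $C_L$ is close to $C_*\ne0$.
\end{proof}

\begin{prop}\label{prop:case2}
If $B(\mu_*)=0$ for some $\mu_*\in\mathcal Z$, then there are solitary waves as in Theorem~\ref{thm:main} with $J=2$ or $J=4$.
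\end{prop}

\begin{proof}
Fix a large $L_1$. If $\alpha_1=B=0$ in \eqref{pulse} for some $L\ge L_1$ and some $\mu$, then Lemma~\ref{lem:phase} gives a solitary wave with $J=2$. So assume that $B\ne0$ wherever $\alpha_1=0$ and $L\ge L_1$.

\emph{Step 1: a path of approximate solutions.} Let $2c_1>0$ be the minimum of $|B|$ on $\{\alpha_1=0,\ L=L_1\}$. Take $L_2>L_1$, and consider the region $L_1\le L\le L_2$, $|\mu-\mu_*|\le e^{-\sigma L}$. By \eqref{alphasign}, the set $\{\alpha_1=0\}$ contains a continuum joining the sides $L=L_1$ and $L=L_2$. This continuum lies in the relatively open set
\[
\{|\alpha_1|<|B|^2\}\setminus\{L=L_1,\ |B|\le c_1\}.
\]
So that set contains a path $s\mapsto(L(s),\mu(s))$, $s\in[0,1]$, joining the two sides.

For $t\in[0.9,1.1]$ and $m'\in[-1,1]$, we apply Proposition~\ref{prop:double} to the solution \eqref{pulse} at parameter $s$, with
\[
\ell:=\frac t\lambda\log\frac1{|B|},\qquad m:=m'|B|^{3/2}.
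\]
By \eqref{pulse}, we have $\ell\ge cL$ and $e^{\gamma L}\lesssim|B|^{-1/99}$. Also $|q_1|=\ell+L$. It follows that
\[
e^{-\theta\lambda_-\ell}\le|B|^{0.98t},\qquad E\lesssim|B|^{1.76}+|m|e^{\gamma(\ell+L)}\lesssim|B|^{1.48}.
\]
Thus we get an even function $w$ with four fronts, and $|\varepsilon|\lesssim|B|^{0.48}$ in \eqref{Phi}.

Let $S_1$ and $S_2$ be the flow force of $w$, with parameter $\mu+m$, at $q=-\ell-L/2$ and at $q=-1$. By \eqref{flowforce}, $S_1=S_2=0$ implies $\tilde\alpha=0$. We now check the signs of $S_1$, $S_2$, and $\Phi_n$ on the faces of the box of parameters $(m',t,s)$.

\emph{Step 2: the faces $m'=\pm1$.} Near $q=-\ell-L/2$ the weight has size $e^{\gamma(\ell+L/2)}$. Hence
\[
|w-u|_q\lesssim|B|^{1.76}+|m|e^{\gamma L/2}
\]
there. At the same place $u$ is within $O(e^{-0.99\sigma L})$ of $K^+(\delta,\mu)$, which is a critical point of $\SSS$ by \eqref{Sexp}. The flow force of $u$ itself is $O(|\alpha_1|)=O(|B|^2)$. Therefore
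\[
S_1=m\big(\partial_\mu S_+(\delta,\mu_*)+o(1)\big)+O(|B|^{1.76}).
\]
This has the sign of $m'$ when $m'=\pm1$.

\emph{Step 3: the faces $t=1.1$ and $t=0.9$.} If $t=1.1$, then $w=\rho+O(|B|^{1.07})$ in $C^1$ at $q=-1$. By Lemma~\ref{lem:per},
\[
S_2=\tfrac12\omega^2|B|^2+O(|B|^{2.07})>0 .
\]

If $t=0.9$, then $|w|_0\lesssim|B|^{0.88}$, and $w_q=0$ at $q=0$. By Lemma~\ref{lem:tail}, the $e_1$-component of $w(0,\cdot)$ is $2C_L|B|^{0.9}(1+o(1))$. On $|q|\le1$, the $e_0$-component of $w$ and its derivative are $O(|B|)$. Since $\nu_j>0$ for $j\ge1$, formula \eqref{Sexp} gives
\[
\SSS(w)(0)\le-2\lambda^2C_L^2|B|^{1.8}(1+o(1))+O(|B|^2).
\]
Now $\beta=O(|B|)$, and for each $q$ the function $\Gamma$ is a multiple of $\A_{11}e_0$. So \eqref{flowforce} shows that the flow force changes by $O(|B|^2)$ between $q=-1$ and $q=0$. Hence $S_2<0$.

\emph{Step 4: the faces $s=0$ and $s=1$.} Choose $\arg B$ continuously along the path, starting in $[0,2\pi)$. At $s=0$ we have $|B|>c_1$. So $\Theta$ is bounded above there, independently of $L_2$ and of the path. At $s=1$, Lemma~\ref{lem:phase} and $\ell\ge D$ give
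\[
\Theta\ge\arg B\ge\tfrac12\omega_+(L_2-L_1)-O(1).
\]
Thus, if $L_2$ is large, there is an integer $n$ such that $\Phi_n<0$ on $s=0$ and $\Phi_n>0$ on $s=1$.

By the Poincar\'e--Miranda theorem, $(S_1,S_2,\Phi_n)$ has a zero in the box. At that point $\tilde\alpha=0$ and $\beta=0$, so $w$ is a solitary wave. Its fronts are at least $cL_1$ apart, and $L_1$ can be arbitrarily large.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $\mathcal Z$ is nonempty, and either Proposition~\ref{prop:case1} or Proposition~\ref{prop:case2} applies. In each case we obtain even solutions of \eqref{height} with $\|w\|_\gamma<\infty$ and $|\mu-\mu_0|\le2C_0\delta$, whose fronts are arbitrarily far apart. Elliptic regularity shows that they are smooth in each layer.

The bores \eqref{family} are within $C\delta$ of a translate of $W_0$ in the norm $|\cdot|_\infty$. All later corrections are $O(\delta)$ in that norm once the fronts are far enough apart. This proves (c), and it also shows that $1+w_p$ is bounded above and below by positive constants. Finally, $F^2=\delta/\mu$, while $F_{\rm cr}$ is bounded away from zero.
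\end{proof}

\appendix
\section{Quoted results and two-layer bores}\label{appendix}

We used two topological facts. The Poincar\'e--Miranda theorem states that a continuous map from a box in $\R^n$ to $\R^n$ has a zero if, for each $i$, its $i$th component has opposite signs on the two faces normal to the $i$th axis. Also, if a continuous function on a rectangle has opposite signs on the top and bottom, then its zero set contains a continuum joining the other two sides.

The next theorem is stated in our variables, with $r$ the ratio of the two densities.

\begin{theorem}[Chen, Walsh, Wheeler \cite{CWWfronts}; see also {\cite[Theorem 1.1]{CWWnote}}]\label{thm:cww}
Let $r\in(0,1)$. Consider the rigid-lid problem with $\mu=(1+\sqrt r)^2$, with $(\kappa,b)=(1,0)$ below $\hat p$, and with $(\kappa,b)=(r,1)$ above $\hat p$. It has two continuous curves of strictly monotone classical bores, along which $\hat p$ varies. Their downstream interface is at height $p_*=1/(1+\sqrt r)$. Each curve emanates from the laminar flow with $\hat p=p_*$. Along each, the bores come arbitrarily close to horizontal stagnation, that is, $\sup(1+w_p)$ is unbounded.
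\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Let $0<r\le1$. The two limiting flows are supercritical precisely when
\[
\frac1{\hat p}+\frac r{1-\hat p}>(1+\sqrt r)^2\qquad\text{and}\qquad\frac{\hat p^2}{p_*}+\frac{(1-\hat p)^2}{1-p_*}>1 .
\]
Both inequalities hold for $\hat p\ne p_*$ by Cauchy--Schwarz. Classical solutions are smooth in each layer. So part (b) follows from Theorem~\ref{thm:cww}.

For part (a), fix $N>0$. Along the curves of Theorem~\ref{thm:cww}, the quantity $\mathcal N$ is continuous, starts at $0$, and is unbounded. So for each $r<1$ there is a bore $w_r$ with $\mathcal N(w_r)=N$. Downstream, $1+\partial_pw_r$ takes the values $p_*/\hat p$ and $(1-p_*)/(1-\hat p)$. Hence $\hat p$ stays in a compact subset of $(0,1)$ as $r\to1$. The equations are uniformly elliptic, so all derivatives of $w_r$ are uniformly bounded in each layer; compare \cite[Section 6.2]{Sin}.

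Pass to a subsequence along which $\hat p$ converges. The limit is not $\frac12$. Otherwise $\sup|w_r|\to0$ by monotonicity, and then $\mathcal N(w_r)\to0$ by interpolation. Translate each $w_r$ so that its interface displacement at $q=0$ is half of the downstream value. A further subsequence converges locally to a monotone solution $W_0$ with $r=1$ and $\mu=4$.

The end states of $W_0$ are laminar and have zero flow force. A laminar flow with interface displacement $a$ has flow force
\[
-\frac{a^2}2\Big(\frac1{\hat p+a}+\frac1{1-\hat p-a}-4\Big),
\]
which vanishes only for $a=0$ and $a=\frac12-\hat p$. By our normalization, $W_0$ joins these two states. Monotonicity now makes the convergence uniform on the strip, and interpolation gives $\mathcal N(W_0)=N$. The strong maximum principle and the Hopf lemma show that $\partial_qW_0\ne0$ in $R$. So (H) holds.

It remains to show that $\mathcal D$ is open. Fix $\hat p\in\mathcal D$, and map each nearby interface to $\hat p$ by a piecewise linear change of the variable $p$. Lemma~\ref{lem:dir} and the implicit function theorem give a nearby front $w$ that joins the two conjugate states and is forced by a term $\alpha\zeta$. Both states have zero flow force, so $\alpha=0$ by \eqref{flowforce}. By \eqref{agmon} and the proof of Lemma~\ref{lem:bore}, zero is a simple isolated eigenvalue at the bottom of the spectrum of $\mathfrak a_{W_0}$ on $H^1_0(R)$. So $\mathfrak a_w$ has exactly one eigenvalue near zero and none below it. Since $w_q$ lies in the kernel of $\mathfrak a_w$, it is the principal eigenfunction, and it does not vanish in $R$. Thus (H) holds for all nearby depth ratios.

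The statements about speed and amplitude follow from Theorem~\ref{thm:main}, with $\mu_0=4$ and $K_0(\hat p)=\frac12-\hat p$.
\end{proof}

\end{document}
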